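\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\nxt}{next}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\pull}{pull}
\def\DEF#1{\textbf{\emph{#1}}}
\def\eps{\varepsilon}

\begin{document}

\title{The Complexity of Finding a Fixed Point of Lloyd's Method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lloyd's $k$-means method stops when its clusters form the Voronoi diagram of their own centroids. Roughgarden and Wang conjectured in 2016 that finding such a clustering, by any means, is PLS-complete. We settle this conjecture, and the answer depends on how the multiplicities of the points are written. When they are written in binary, the problem is PLS-complete for each fixed $k\ge 2$, and also for points in $\RR^3$. For $n$ unweighted points in $\RR^d$ we find a fixed point with $O(n^4kd\log n)$ arithmetic operations, whatever the coordinates are. In that setting the conjecture is therefore false, unless all of PLS can be solved in polynomial time.

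\medskip
\textbf{Keywords:} $k$-means, Lloyd's method, centroidal Voronoi diagram, local search, PLS-complete, inverse Voronoi problem.
\end{abstract}

\section{Introduction}

Let $X$ be a set of $n$ points in $\RR^d$, where each $p\in X$ has a positive integer weight $w(p)$. The weight, the \DEF{centroid} and the \DEF{cost} of a nonempty set $A\subseteq X$ are
\[
w(A)=\sum_{p\in A}w(p),\qquad c_A=\frac{1}{w(A)}\sum_{p\in A}w(p)\,p,\qquad \cost(A)=\sum_{p\in A}w(p)\,|p-c_A|^2 .
\]
A \DEF{$k$-partition} is a partition of $X$ into $k$ nonempty \DEF{clusters}, and its cost is the sum of their costs. It is \DEF{stable} if
\[
|p-c_A|\le |p-c_B|\qquad\text{for all distinct clusters $A,B$ and all $p\in A$,}
\]
and \DEF{strictly stable} if all these inequalities are strict. Thus, in a stable partition each cluster lies in the Voronoi cell of its centroid.

Lloyd's method~\cite{Lloyd82}, also called the $k$-means method, is the standard heuristic for finding a cheap $k$-partition. It repeatedly sends every point to a closest centroid and then recomputes the centroids. Whatever rule is used for ties, its fixed points are stable, and every strictly stable partition is a fixed point. The method may need exponentially many iterations~\cite{Vattani11}, and predicting where it ends is PSPACE-hard~\cite{RW16}. This leaves the possibility that some other algorithm finds a fixed point quickly.

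\begin{quote}
\textsc{Lloyd Fixed Point}\\
Input: $(X,w,k)$, where $X\subset\QQ^d$ has $n$ points, $w$ gives positive integer weights written in binary, and $1\le k\le n$.\\
Task: Find a stable $k$-partition of $X$.
\end{quote}

The clusters have to be nonempty, as otherwise one could return the single cluster $X$. Roughgarden and Wang~\cite{RW16} raised the problem of computing an arbitrary local optimum of the $k$-means method, and conjectured that it is complete for the class PLS of local search problems.

\paragraph{Our results.}
We first show that \textsc{Lloyd Fixed Point} is PLS-complete for each fixed $k\ge2$ (Theorem~\ref{thm:two}), and also for $d=3$ (Theorem~\ref{thm:three}). The two restrictions cannot be expected to combine, since for fixed $k$ and $d$ all Voronoi partitions can be listed in polynomial time~\cite{IKI94}.

Then we show that the hardness needs very large weights. With $N=w(X)$, a strictly stable $k$-partition can be found in $O(nN^2\log N)$ steps of $O(nkd)$ arithmetic operations each (Theorem~\ref{thm:algorithm}). We can also ensure that it costs no more than any given $k$-partition. This is polynomial for the usual input of the $k$-means method, a plain list of points. Hence the conjecture holds for binary weights, and it fails for unweighted points unless $\mathrm{PLS}=\mathrm{FP}$. To our knowledge, neither a hardness result nor a worst-case polynomial algorithm was known.

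Both results revolve around one effect. A point attracts its own centroid, and so it has a built-in preference for its current cluster. When it nevertheless wants to leave, moving it saves a substantial amount. The algorithm exploits this. For a reduction it is the main obstacle, because the usual hard instances of local search rely on large terms that cancel and leave an exponentially small gain.

Our reductions prescribe the cells, as in the approach of Bonnet, Cabello, Mohar and P\'erez-Ros\'es~\cite{BCMP18} to the inverse Voronoi problem in graphs. They start from the cells instead of the sites, and note that the cells form a Voronoi diagram exactly when the sites are pairwise compatible. In their reduction for pathwidth, the prescribed cell leaves a site only the choice of one number, neighbouring cells compare their numbers at the boundary, and a multicolored independent set is handed along a sequence of columns. Our constructions have some similar features. Two new difficulties appear: the cells are not part of our input and must be forced by the points, and every comparison is blurred by the effect described above.

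\paragraph{Related work.}
Superpolynomial lower bounds for Lloyd's method are due to Arthur and Vassilvitskii~\cite{AV06} and, in the plane, to Vattani~\cite{Vattani11}. Its smoothed running time is polynomial~\cite{AMR11}. The closest algorithmic result is by Har-Peled and Sadri~\cite{HS05}, who move one misplaced point at a time and bound the number of moves by a polynomial in $n$ and the spread of $X$. The spread can be exponential in the input size. We remove it by also relocating centroids, an operation familiar from swap heuristics~\cite{Kanungo04}.

The closest hardness result is by Manthey, Morawietz, van Rhijn and Sommer~\cite{MMRS24}: finding a local optimum of the Hartigan--Wong method is PLS-complete, already for $k=2$. That method moves a point whenever this lowers the cost. Its local optima can be a proper subset of the stable partitions~\cite{TV10}, so its hardness does not carry over. Local optimization of quadratic Boolean functions is PLS-complete by the theorem of Sch\"affer and Yannakakis~\cite{SY91}. We need a version in which small gains are ignored, in the spirit of the result of Skopalik and V\"ocking~\cite{SV08} on approximate equilibria of congestion games, and we prove it from scratch.

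\paragraph{Roadmap.}
Section~\ref{sec:basics} collects the tools. Section~\ref{sec:network} proves the hardness of an equilibrium problem with tolerances, and Section~\ref{sec:transform} brings that problem into a geometric form. Sections~\ref{sec:two} and~\ref{sec:three} treat two clusters and three dimensions. The algorithm is in Section~\ref{sec:algorithm}, which depends only on Section~\ref{sec:basics}. We end with some questions.

\section{Basics}
\label{sec:basics}

We write $[k]=\{1,\dots,k\}$. For a matrix, $\|\cdot\|_\infty$ is the largest sum of absolute values in a row.

\paragraph{Centroids and costs.}
For disjoint nonempty sets $A,B$ we have the standard identity
\begin{equation}\label{eq:merge}
\cost(A\cup B)-\cost(A)-\cost(B)=\frac{w(A)w(B)}{w(A)+w(B)}\,|c_A-c_B|^2 .
\end{equation}
For $p\in A\ne\{p\}$ and $p\notin B$ it gives
\begin{align}
\cost(A)-\cost(A\setminus\{p\})&=\frac{w(p)w(A)}{w(A)-w(p)}\,|p-c_A|^2,\label{eq:remove}\\
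\cost(B\cup\{p\})-\cost(B)&=\frac{w(p)w(B)}{w(B)+w(p)}\,|p-c_B|^2.\label{eq:add}
\end{align}

\paragraph{The class PLS.}
An instance of a problem in PLS~\cite{JPY88} has feasible solutions, which are bit strings of a fixed polynomial length that can be recognized in polynomial time. In polynomial time we can also compute a feasible solution $z_0$ and, for each feasible $z$, a value $\val(z)\in\{0,\dots,2^m-1\}$ and a feasible solution $\nxt(z)$. We have $\val(\nxt(z))>\val(z)$ unless $z$ is a local optimum. The task is to find a local optimum. A reduction maps instances to instances, and solutions back to solutions, in polynomial time.

\begin{lemma}\label{le:member}
\textsc{Lloyd Fixed Point} is in PLS.
\end{lemma}
\begin{proof}
A neighbour of a $k$-partition is obtained by moving one point to a cluster whose centroid is strictly closer to it than its own. Such a point is not alone in its cluster, and the move lowers the cost by \eqref{eq:remove} and~\eqref{eq:add}. Thus the local optima are the stable partitions. All costs are rationals of polynomial length, so negating, scaling, shifting and rounding them gives suitable integer values.
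\end{proof}

\paragraph{Large parameters.}
Our constructions use rational weights; multiplying them by a common denominator changes no centroid. Each geometric construction has three parameters, which are chosen one after another. In a term such as $O(1/\Omega)$, the hidden factor may depend on the data fixed before $\Omega$, but not on $\Omega$, on later parameters, or on the partition. Each such factor comes from an explicit rational expression of bounded degree in those data, and is at most exponential in a polynomial of their length. Therefore ``large enough'' and ``small enough'' can always be achieved with a power of two of polynomial length.

\section{Hardness of equilibria with tolerances}
\label{sec:network}

Consider a polynomial with rational coefficients
\[
\Psi(y)=\sum_{i\in[\nu]}h_iy_i+\sum_{i<j}J_{ij}y_iy_j ,
\]
and set $J_{ji}=J_{ij}$ and $J_{ii}=0$. We call $J_{ij}$ the \DEF{coupling} of $y_i$ and $y_j$. The \DEF{field} of $y_i$ is $F_i=h_i+\sum_jJ_{ij}y_j$.

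\begin{quote}
\textsc{Tolerant Equilibrium}\\
Input: $\Psi$, rational tolerances $\tau_1,\dots,\tau_\nu>0$, a set of \DEF{rigid} variables, and a positive integer $P$ written in unary. We require that $|J_{ij}|\le P\tau_i$ for all $i,j$, and that no two rigid variables are coupled.\\
Task: Find a rational $y\in[0,1]^\nu$, with all rigid variables in $\{0,1\}$, such that for each $i$
\[
F_i\ge\tau_i\Longrightarrow y_i=1\qquad\text{and}\qquad F_i\le-\tau_i\Longrightarrow y_i=0 .
\]
\end{quote}

A maximizer of $\Psi$ over $\{0,1\}^\nu$ is always a solution. The tolerances may differ by exponential factors, but each variable senses its own field only with polynomial precision.

\begin{theorem}\label{thm:network}
\textsc{Tolerant Equilibrium} is PLS-hard.
\end{theorem}

Fix an instance of a problem in PLS, with the notation of Section~\ref{sec:basics}. We store a lower bound on the best value in binary and support each digit $1$ with a witness, as in a binary search with an NP oracle. The more significant digits live at larger scales. A circuit at a small scale improves the last witness. The improved solution then climbs back through the scales, one column at a time, like a carry in an addition. It is checked in every column.

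\paragraph{Certificates.}
We read $u\in\{0,1\}^m$ as a binary number whose most significant bit is $u_1$. Take a Boolean circuit of fan-in at most two that accepts $(z,u)$ exactly when $z$ is feasible and $\val(z)>u$. We form its usual conflict graph $H$. Each input bit gives a class of two vertices, one for each value. Each gate gives a class with one vertex for each row of its truth table; for the output gate we keep only the accepting rows. Two vertices are adjacent if they are in the same class or if they give different values to some wire.

Let $\ell$ be the number of classes. A \DEF{certificate} is an independent set of $H$ with one vertex in each class. Certificates correspond bijectively to accepted pairs $(z,u)$, and both directions are computable in polynomial time. We identify a certificate with its pair and with its incidence vector. Let $a_t$ be the vertex that stands for $u_t=0$.

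\paragraph{Gates and registers.}
We build $\Psi$ as a sum of two kinds of gadgets. The total number $\nu$ of variables will not depend on the coefficients, and we set $K=100\nu$. A \emph{literal} is an expression $y_i$ or $1-y_i$.

\begin{itemize}
\item A \DEF{gate} of \emph{strength} $\lambda$ on two literals $l,l'$ is a new variable $o$ with tolerance $\lambda/2$. It contributes $\lambda\,o\,(2l+2l'-3)$ to $\Psi$.

\item A \DEF{register} has two parameters $\eta\le\lambda$. It reads an \emph{input} $(\iota_a)_{a\in V(H)}$, consisting of gates, and \emph{blockers} $b_1,\dots,b_m$, each of which is $0$, $1$ or a rigid variable. It has a new variable $y_a$ with tolerance $\eta$ for each $a\in V(H)$, and a new rigid variable $s$ with tolerance $\lambda$, its \DEF{flag}. It contributes
\[
\eta\sum_a y_a(2\iota_a-1)+K\lambda\,s\Bigl(2\sum_a y_a-2\ell+1\Bigr)-K^2\lambda\Bigl(\sum_{aa'\in E(H)}y_ay_{a'}+\sum_{t\in[m]}b_t\,y_{a_t}\Bigr).
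\]
Its \emph{output} $(o_a)_{a\in V(H)}$ consists of new gates of strength $\lambda$, where $o_a$ has the literals $s$ and $y_a$.
\end{itemize}
Given values of the blockers, a certificate $(z,u)$ is \DEF{admissible} for the register if $u_t\ge b_t$ for all $t\in[m]$.

\paragraph{The construction.}
Consider the following computation. It receives $m$ blocks of $|V(H)|$ bits, each of them zero or a certificate. Let $S\in\{0,1\}^m$ indicate the nonzero blocks. Let $z^*$ be the solution in the last nonzero block, or $z_0$ if there is no such block. The output is the certificate $(\nxt(z^*),S)$ if $\val(\nxt(z^*))>S$, and zero otherwise. This takes polynomial time. Hence we can construct a circuit $\Gamma$ for it with polynomially many gates, say $g\ge1$, in which each gate is a conjunction of two literals and each output bit is a gate.

Set $\eta_j=K^{-2j}$. The polynomial $\Psi$ consists of the following gadgets.
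\begin{itemize}
\item For $j\in[m]$, a \emph{digit register} $D_j$ with $\eta=\eta_j$ and $\lambda=K^5\eta_j$. We call its flag $s_j$. Its blockers are $(s_1,\dots,s_{j-1},0,1,\dots,1)$, and its input is the output of the register $C_j$ defined next.
\item For $j\in[m+g]$, a \emph{carry register} $C_j$ with $\eta=\eta_j$ and $\lambda=K^3\eta_j$. Its blockers are $(s_1,\dots,s_j,1,\dots,1)$ if $j<m$, and $(s_1,\dots,s_m)$ otherwise. Its input is the output of $C_{j+1}$, or of $\Gamma$ when $j=m+g$.
\item The gates of $\Gamma$, applied to the outputs of $D_1,\dots,D_m$. The $r$-th gate in a topological order has strength $K^{-r}\eta_m$.
\end{itemize}
The flags are the only rigid variables, and no two of them are coupled. The scales have the following three properties.
\begin{itemize}
\item[(P1)] Outside its own term, a gate of strength $\lambda$ has couplings of absolute value at most $4\lambda/K$. Indeed, it is read only by gates of strength at most $\lambda/K$ and by registers with $\eta\le\lambda/K$.
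\item[(P2)] Outside the term with coefficient $K\lambda$, the flag of a register has couplings of absolute value at most $2\lambda$. This is clear for its output gates. As a blocker, $s_j$ appears in $C_i$ for $i\ge j$, with coupling $-K^5\eta_i$, and in $D_i$ for $i>j$, with coupling $-K^7\eta_i$. Both are at most $K^5\eta_j$ in absolute value.
\item[(P3)] A variable $y_a$ of a register appears only in that register and in its output gate $o_a$. Its couplings have absolute value at most $K^2\lambda\le K^7\eta$.
\end{itemize}
In particular, we have a valid instance with $P=K^7$. Fix any solution of it.

\begin{lemma}\label{le:gate}
A gate has value $1$ if both its literals are $1$, and value $0$ if one of them is $0$.
\end{lemma}
\begin{proof}
Its own term adds $\lambda$ to its field in the first case, and at most $-\lambda$ in the second. By (P1), the other terms change the field by at most $4\nu\lambda/K<\lambda/2$.
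\end{proof}

\begin{lemma}\label{le:register}
Every register satisfies the following.
\begin{itemize}
\item[\rm(a)] If its flag is $0$, then its output is zero.
\item[\rm(b)] If its flag is $1$, then its output is an admissible certificate.
\item[\rm(c)] If its input is an admissible certificate, then its flag is $1$.
\end{itemize}
\end{lemma}
\begin{proof}
Item (a) follows from Lemma~\ref{le:gate}. Let $\pi_a$ be the sum of $y_{a'}$ over the neighbours $a'$ of $a$ in $H$, increased by $b_t$ if $a=a_t$. By (P3) and (P2), the fields of $y_a$ and $s$ satisfy
\begin{gather}
F_a=\eta(2\iota_a-1)+2K\lambda s+2\lambda o_a-K^2\lambda\pi_a,\label{eq:Fa}\\
\Bigl|F_s-K\lambda\bigl(2\textstyle\sum_a y_a-2\ell+1\bigr)\Bigr|\le2\nu\lambda=K\lambda/50.\label{eq:Fs}
\end{gather}

For (b), assume $s=1$. Then $F_s>-\lambda$, and \eqref{eq:Fs} gives $\sum_ay_a>\ell-2/3$. Whenever $y_a>0$ we have $F_a>-\eta$, and \eqref{eq:Fa} gives $\pi_a<3/K$. Each class is a clique, so a class with two positive variables has sum below $6/K$. Thus each class has sum at most $1$, and consequently each class has sum above $1/3$. It follows that each class has exactly one positive variable, whose value exceeds $1/3$. Since $\pi_a<3/K$ for the corresponding vertices, they are pairwise nonadjacent, and none of them is a vertex $a_t$ with $b_t=1$. They form an admissible certificate, and each of them has $\pi_a=0$. Now \eqref{eq:Fa} gives $F_a\ge\eta$, and hence $y_a=1$, for these vertices. By Lemma~\ref{le:gate} the output is this certificate.

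For (c), let the input be an admissible certificate $I$ and suppose that $s=0$. By (a) the output is zero. For $a\notin I$, equation~\eqref{eq:Fa} gives $F_a\le-\eta$, so $y_a=0$. For $a\in I$ we then have $\pi_a=0$ and $F_a=\eta$, so $y_a=1$. Thus $\sum_a y_a=\ell$, and \eqref{eq:Fs} gives $F_s\ge\lambda$. This contradicts $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
By Lemma~\ref{le:register}, the output of each digit register is zero or a certificate. By Lemma~\ref{le:gate} and induction, the gates of $\Gamma$ perform the intended computation, with $S=(s_1,\dots,s_m)$. We claim that $z^*$ is a local optimum.

First we show that $\val(z^*)\ge S$. This is trivial if $S=0$. Otherwise let $j$ be the last index with $s_j=1$, and let $(z^*,u)$ be the output of $D_j$. The blockers of $D_j$ spell the number $S-1$. Thus $\val(z^*)>u\ge S-1$.

Suppose that $z^*$ is not a local optimum. Then $\Gamma$ outputs the certificate $(\nxt(z^*),S)$. It is admissible for $C_{m+g}$, so this register has flag $1$. Let $j$ be the smallest index such that $C_j$ has flag $1$, and let $(z,u)$ be the output of $C_j$.

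If $j>m$, then $C_{j-1}$ has the same blockers as $C_j$. It has flag $1$ by Lemma~\ref{le:register}(c), against the choice of $j$. Thus $j\le m$. The certificate $(z,u)$ is admissible for $C_j$, and therefore also for $D_j$. This gives $s_j=1$, and then admissibility for $C_j$ gives $u_t=1$ for all $t\ge j$. If $j>1$, then $(z,u)$ is admissible for $C_{j-1}$, again against the choice of $j$. If $j=1$, then $\val(z)>u=2^m-1$, which is impossible.
\end{proof}

\section{Transforming to comparisons between cells}
\label{sec:transform}

A point near the boundary of two Voronoi cells can only compare two sites and join one of them. We first rewrite \textsc{Tolerant Equilibrium} using such comparisons alone, and then explain how points perform them.

\subsection{Transforming to an orientation problem}

Let $G$ be a loopless multigraph. Each vertex $v$ has a rational weight $W_v>0$. Each edge $e$ has a first end $\alpha_e$, a second end $\beta_e$, a rational weight $\omega_e>0$ and a rational threshold $\theta_e$. An \emph{orientation} assigns each edge to one of its ends. The \DEF{load} $x_v$ is the total weight of the edges assigned to $v$, divided by $W_v$. We set $\gap(e)=x_{\alpha_e}-x_{\beta_e}-\theta_e$.

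\begin{quote}
\textsc{Load Orientation}\\
Input: $(G,W,\omega,\theta)$ as above.\\
Task: Find an orientation in which $\gap(e)\ge0$ for each edge $e$ assigned to $\alpha_e$, and $\gap(e)\le0$ for each edge $e$ assigned to $\beta_e$.
\end{quote}

Let $1/\delta$ be a common denominator of all the numbers $\omega_e/W_v$ and $\theta_e$. Every gap is a multiple of $\delta$. Hence it suffices to satisfy the inequalities with an error smaller than $\delta$.

\begin{theorem}\label{thm:orientation}
\textsc{Load Orientation} is PLS-hard.
\end{theorem}
\begin{proof}
Take an instance of \textsc{Tolerant Equilibrium} and set $L=20\nu P$. Let $\kappa_i=1/L$ if $y_i$ is rigid, and $\kappa_i=1$ otherwise. Define
\[
M_i=L^2\kappa_i^2,\qquad \mu_i=\frac1{L^2\kappa_i},\qquad E_{ij}=\frac{J_{ij}}{L^2\tau_i\kappa_i\kappa_j}.
\]
Note that $M_i$ is an integer, equal to $1$ for rigid variables, and that $\mu_i\ge1/L^2$. Rigid variables are not coupled to each other, so $|E_{ij}|\le P/L$ and $\|E\|_\infty\le1/20$. Thus the rational matrix
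\[
B=I-(I+E)^{-1}=E-E^2+E^3-\cdots
\]
exists and has $\|B\|_\infty\le1/19$. Let $T$ be the diagonal matrix of the tolerances. Since $TE$ is symmetric, so is each $TE^r$, and so is $C=TB$. We have $\sum_j|C_{ij}|\le\tau_i/19$.

The graph $G$ is built as follows.
\begin{itemize}
\item For each $i\in[\nu]$ there are two vertices $i^+$ and $i^-$, both of weight
\[
W_i=\tau_i-C_{ii}+\sum_{j\ne i}|C_{ij}|\ \ge\ 18\tau_i/19 .
\]
\item From $i^+$ to $i^-$ there are $M_i$ \emph{value edges} of weight $\tau_i\kappa_i/(2M_i)$. The $r$-th of them has threshold $\mu_i(r-\frac12-h_i/\tau_i)$. We let $y_i$ be the fraction of them that is assigned to $i^+$.
\item A \emph{ladder} of gain $\gamma$ from $v$ to $v'$ consists of $4L^2$ edges of weight $\gamma/L^2$, with thresholds $(r-\frac12)/L^2$ for the integers $-2L^2<r\le2L^2$. For each $i<j$ with $C_{ij}\neq0$ we add two ladders of gain $|C_{ij}|$. If $C_{ij}>0$, they go from $i^+$ to $j^-$ and from $i^-$ to $j^+$. If $C_{ij}<0$, they go from $i^+$ to $j^+$ and from $i^-$ to $j^-$.
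\end{itemize}
The \emph{flow} of a ladder into one of its ends is the weight that it assigns to this end, minus $2\gamma$. The flows into the two ends are opposite and have absolute value at most $2\gamma$. Define the shifted loads
\[
\bar x_{i^\pm}=\frac1{W_i}\Bigl(\pm\frac{\tau_i\kappa_iy_i}2+\text{total flow into }i^\pm\Bigr).
\]
Each $\bar x_v$ differs from $x_v$ by a constant that does not depend on the orientation. The thresholds listed above are meant for the shifted loads; the actual thresholds are obtained by correcting for these constants.

Consider a solution of this instance. We have $|\bar x_v|\le(\frac12+\frac2{19})\frac{19}{18}<1$ for each $v$. In a ladder from $v$ to $v'$, the edges with threshold below $\bar x_v-\bar x_{v'}$ are assigned to $v$, and those with threshold above it are assigned to $v'$. As this difference lies in $(-2,2)$, the flow into $v$ equals $\gamma(\bar x_v-\bar x_{v'})$ up to an error of at most $\gamma/(2L^2)$.

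Set $\zeta_i=\bar x_{i^+}-\bar x_{i^-}$. The two ladders of a pair $\{i,j\}$ add $|C_{ij}|\zeta_i+C_{ij}\zeta_j$ to $W_i\zeta_i$, up to an error of at most $|C_{ij}|/L^2$. Summing over $j$ and using the definition of $W_i$ we get
\[
\Bigl|\tau_i\zeta_i-\sum_jC_{ij}\zeta_j-\tau_i\kappa_iy_i\Bigr|\le\frac{\tau_i}{19L^2}.
\]
In other words, $(I-B)\zeta$ differs from the vector $(\kappa_iy_i)_i$ by at most $1/(19L^2)$ in each coordinate. We multiply by $I+E=(I-B)^{-1}$ and divide the $i$-th coordinate by $\mu_i$ to obtain
\[
\Bigl|\frac{\zeta_i}{\mu_i}-M_iy_i-\frac1{\tau_i}\sum_jJ_{ij}y_j\Bigr|<\frac14 .
\]
Hence the gap of the $r$-th value edge of $i$, divided by $\mu_i$, is within $1/4$ of
\[
M_iy_i-r+\tfrac12+F_i/\tau_i .
\]
Exactly $M_iy_i$ value edges are assigned to $i^+$. If $F_i\ge\tau_i$ and $y_i<1$, then the first $M_iy_i+1$ value edges have positive gap and are all assigned to $i^+$, a contradiction. If $F_i\le-\tau_i$ and $y_i>0$, then all value edges with $r\ge M_iy_i$ have negative gap and are assigned to $i^-$, again a contradiction. Finally, $y_i\in\{0,1\}$ when $M_i=1$. Thus $y$ solves the instance of \textsc{Tolerant Equilibrium}.
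\end{proof}

\subsection{Prescribing the cells}

A \DEF{frame} consists of the following rational data in $\RR^d$.
\begin{itemize}
\item Distinct \DEF{anchors} $a_1,\dots,a_k$ with positive weights $W_1,\dots,W_k$.
\item Further distinct weighted points, the \DEF{guides}, each with a unique closest anchor.
\item A list of \DEF{contacts} $q_e$, with repetitions allowed, each with a weight $w_e>0$ and a threshold $t_e$. Each $q_e$ has exactly two closest anchors, $a_{i(e)}$ and $a_{j(e)}$.
\end{itemize}
The anchors will fix the cells up to a tiny displacement of the sites. When each contact is assigned to one of its two anchors, we define
\[
\vec x_i=\frac1{W_i}\sum_{e\text{ assigned to }a_i}w_e(q_e-a_i),\qquad
\pull(e)=(q_e-a_{i(e)})\cdot\vec x_{i(e)}-(q_e-a_{j(e)})\cdot\vec x_{j(e)} .
\]

\begin{lemma}\label{le:frame}
Given a frame and a large enough $\Omega$, we can construct a weighted set $X$ that consists of the anchors with weights $\Omega W_i$, the guides, and for each contact a \DEF{probe} $p_e=q_e+O(1/\Omega)$ of weight $w_e$, such that the following holds. In each stable $k$-partition of $X$ with one anchor per cluster, $p_e$ lies with $a_{i(e)}$ or with $a_{j(e)}$. For the resulting assignment, $\pull(e)\ge t_e-1$ in the first case and $\pull(e)\le t_e+1$ in the second.
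\end{lemma}
\begin{proof}
Let $\vec b_i$ be the sum of $w(p)(p-a_i)/W_i$ over the guides $p$ whose closest anchor is $a_i$. For a contact $e$ with $i=i(e)$ and $j=j(e)$, set $p_e=q_e+\xi_e(a_i-a_j)/\Omega$, where $\xi_e$ is a rational number such that
\[
\bigl|\,\xi_e|a_i-a_j|^2+(q_e-a_i)\cdot\vec b_i-(q_e-a_j)\cdot\vec b_j+t_e\,\bigr|\le\tfrac12 .
\]
We use the slack in this inequality to make the probes distinct.

Consider a stable partition with one anchor per cluster, and let $c_i$ be the centroid of the cluster of $a_i$. Then $c_i=a_i+O(1/\Omega)$. For large $\Omega$, stability puts each guide with its closest anchor and each probe with one of its two anchors. Therefore $c_i=a_i+(\vec b_i+\vec x_i)/\Omega+O(1/\Omega^2)$. Expanding the squares and using $|q_e-a_i|=|q_e-a_j|$, we get
\begin{multline*}
\frac\Omega2\bigl(|p_e-c_j|^2-|p_e-c_i|^2\bigr)\\
=\xi_e|a_i-a_j|^2+(q_e-a_i)\cdot(\vec b_i+\vec x_i)-(q_e-a_j)\cdot(\vec b_j+\vec x_j)+O(1/\Omega).
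\end{multline*}
For large $\Omega$ the right side is within $1$ of $\pull(e)-t_e$. The left side is nonnegative if $p_e$ lies with $a_i$, and nonpositive if it lies with $a_j$.
\end{proof}

We call a cluster \DEF{stray} if it contains no anchor. If a $k$-partition has no stray cluster, then it has one anchor per cluster. The purpose of the guides is to make stray clusters unstable.

\section{Hardness for two clusters}
\label{sec:two}

\begin{theorem}\label{thm:two}
For each fixed $k\ge2$, \textsc{Lloyd Fixed Point} is PLS-complete.
\end{theorem}

Take an instance $(G,W,\omega,\theta)$ of \textsc{Load Orientation}. We choose pairwise orthogonal rational vectors $r_v$, for $v\in V(G)$, with $|r_v|^2=1/W_v$. This is possible in polynomial dimension: a positive fraction $a/b$ equals $ab/b^2$, and each power of two in the binary expansion of $ab$ is a sum of at most two squares. For a large parameter $\Lambda$ define
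\[
f_e=\omega_e(r_{\alpha_e}-r_{\beta_e}),\qquad u_e=(1,\Lambda f_e),\qquad U=\{u_e\mid e\in E(G)\}.
\]
Set $\rho=2/3$, and let $T$ be the smallest integer such that $\rho^T|u|\le1/2$ for all $u\in U$. The frame uses one additional coordinate, which we write first, and a large parameter $Z$.
\begin{itemize}
\item The anchors are $a_1=(1,0)$ and $a_2=(-1,0)$, both of weight $1$.
\item For $t=0,\dots,T$, the guides of \emph{layer} $t$ are the points $(1,\rho^tu)$ with $u\in U$. Each has weight $Z^{t+1}$.
\item Each edge $e$ has the contact $q_e=(0,u_e)$ of weight $1$, with $i(e)=1$ and $j(e)=2$. Its threshold is given in the proof of the theorem.
\end{itemize}
We fix $\Lambda$, then $Z$, then $\Omega$, and let $X$ be the set from Lemma~\ref{le:frame}.

\begin{lemma}\label{le:stray2}
No stable $2$-partition of $X$ has a stray cluster.
\end{lemma}
\begin{proof}
Suppose that $B$ is stray. The other cluster $A$ contains both anchors, so $c_A=O(1/\Omega)$. Stability implies
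\begin{equation}\label{eq:stray}
2p\cdot c_B-|c_B|^2\le O(1/\Omega)\qquad\text{for all }p\in A.
\end{equation}
Each convex combination $\bar u$ of $U$ has $|\bar u|\ge1$, and some $u\in U$ satisfies $u\cdot\bar u\ge|\bar u|^2$. Below, $u$ is always chosen in this way.

If $B$ contains only probes, then $c_B=(0,\bar u)+O(1/\Omega)$ for some such $\bar u$. The guide $p=(1,u)$ is in $A$, and for it the left side of~\eqref{eq:stray} is at least $1-O(1/\Omega)$.

Otherwise, let $t$ be the largest index of a layer that meets $B$. Then $c_B=(1,\rho^t\bar u)+O(1/Z)$ for some $\bar u$. If $t<T$, then $p=(1,\rho^{t+1}u)$ is in $A$, and the left side of~\eqref{eq:stray} is at least
\[
1+(2\rho-1)\rho^{2t}|\bar u|^2-O(1/Z)\ \ge\ 1-O(1/Z).
\]
If $t=T$, then for $p=a_1$ it is at least $3/4-O(1/Z)$. Each case contradicts~\eqref{eq:stray} when $Z$ and $\Omega$ are large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
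Membership is Lemma~\ref{le:member}. For hardness we start with $k=2$. An assignment of the contacts defines an orientation: if $q_e$ is assigned to $a_1$, we assign $e$ to $\alpha_e$ and set $\sigma_e=1$; otherwise we assign $e$ to $\beta_e$ and set $\sigma_e=-1$. Then
\[
\pull(e)=\sum_{e'}\sigma_{e'}(2+\Lambda^2f_e\cdot f_{e'})
\qquad\text{and}\qquad
\sum_{e'}\sigma_{e'}f_{e'}=\sum_v(2W_vx_v-d_v)\,r_v,
\]
where $d_v$ is the total weight of the edges incident to $v$. We choose
\[
t_e=\Lambda^2\omega_e\bigl(2\theta_e-d_{\alpha_e}/W_{\alpha_e}+d_{\beta_e}/W_{\beta_e}\bigr),
\]
so that $\pull(e)-t_e=2\Lambda^2\omega_e\gap(e)+2\sum_{e'}\sigma_{e'}$. By Lemmas~\ref{le:frame} and~\ref{le:stray2}, each stable $2$-partition gives an orientation that satisfies the inequality for $e$ with error at most $(2|E(G)|+1)/(2\Lambda^2\omega_e)$. For large $\Lambda$ this is smaller than $\delta$, and the orientation is a solution. Now apply Theorem~\ref{thm:orientation}.

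To pass from $k$ to $k+1$, let $X$ lie in a ball of rational radius $R$ around the origin. Add a point $p$ with $|p|=10R$ and weight $100\,w(X)$. In a $(k+1)$-partition, the centroid of the cluster of $p$ is within distance $R$ of $p$, and all other centroids are in the ball. If the partition is stable, then $p$ is alone in its cluster, and the other clusters form a stable $k$-partition of $X$.
\end{proof}

\section{Hardness in three dimensions}
\label{sec:three}

\begin{theorem}\label{thm:three}
\textsc{Lloyd Fixed Point} is PLS-complete for points in $\RR^3$.
\end{theorem}

This time each vertex of the \textsc{Load Orientation} instance gets its own cell, and its load is the displacement of the site along the first axis. As in~\cite{CMRR18}, we use a variant of the moment curve to make all cells touch each other.

Assume that $V(G)=[k]$ and $W_1\le\dots\le W_k$. Set $R=20k^3$, and let $0<\eps\le1/10$ be a small parameter. The anchors are
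\[
a_i=R^im_i,\qquad\text{where } m_i=(\eps,i,i^2),
\]
and $a_i$ has weight $W_i$.

\begin{lemma}\label{le:contact}
For all $i<j$ we can compute a rational point $q_{ij}$ whose closest anchors are exactly $a_i$ and $a_j$. Its first coordinate is at least $1/\eps$, and its other coordinates are bounded independently of $\eps$.
\end{lemma}
\begin{proof}
Let $g(t)=(t-i-\frac13)(t-j+\frac13)=g_0+g_1t+t^2$. We have $g_0>1$ and $g(i)=g(j)\ge2/9$. Moreover, $g(t)\le k^2$ for $t\in[k]$, and $g(t)<0$ for the integers $i<t<j$. Define
\[
s=\frac{R^{2j}|m_j|^2-R^{2i}|m_i|^2}{R^j-R^i},\qquad \lambda=\frac s{2g(i)},\qquad q_{ij}=\lambda\,(g_0/\eps,\,g_1,\,1).
\]
Since $|m_t|$ increases with $t$, we have $R^j|m_j|^2\le s\le2R^j|m_j|^2$. In particular $\lambda\ge1$, and $\lambda$ is bounded independently of $\eps$. This proves the claims about the coordinates.

The closest anchors are those that maximize
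\[
\varphi(t)=|q_{ij}|^2-|q_{ij}-a_t|^2=R^t\bigl(2\lambda g(t)-R^t|m_t|^2\bigr).
\]
The choice of $s$ gives $\varphi(j)=\varphi(i)\ge R^is/2>0$. For each $t\in[k]$ we have $2\lambda g(t)\le5k^2s$. If $t<i$, this gives $\varphi(t)\le5k^2R^{i-1}s<\varphi(i)$. If $i<t<j$, then $\varphi(t)<0$ because $g(t)<0$. If $t>j$, then $\varphi(t)<0$ because $5k^2s\le10k^2R^j|m_j|^2<R^t|m_t|^2$.
\end{proof}

We complete the frame as follows.
\begin{itemize}
\item An edge $e$ with ends $i<j$ has the contact $q_e=q_{ij}$, with $i(e)=\alpha_e$ and $j(e)=\beta_e$. Let $\rho_e$ be the first coordinate of $q_e$. We set $w_e=\omega_e/\rho_e$ and $t_e=\rho_e\theta_e$. For small $\eps$, the distance from $q_e$ to the first axis is at most $\rho_e/10$.
\item Let $T$ be the smallest integer with $(3/2)^T\ge\max_e\rho_e$. For $t=0,\dots,T$ there is a guide $h_t=(\eta_t,0,0)$ of weight $Z^{T+1-t}$, where $(3/2)^t\le\eta_t\le1.01\cdot(3/2)^t$. The anchors have distinct first coordinates, so at most $k^2$ points of the first axis are equidistant from two anchors. We choose $\eta_t$ to avoid them.
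\end{itemize}
We fix $\eps$, then $Z$, then $\Omega$, and let $X$ be the set from Lemma~\ref{le:frame}.

\begin{lemma}\label{le:stray3}
No stable $k$-partition of $X$ has a stray cluster.
\end{lemma}
\begin{proof}
All anchors lie in the half-space $\{(x,y,z)\mid x\le\eps y\}$, which is at distance at least $0.99\eta_t$ from $h_t$. The centroid of a cluster that contains an anchor is within $O(1/\Omega)$ of this half-space. Thus stability gives the following rule.
\begin{itemize}
\item[$(*)$] If some centroid is within distance $0.9\eta_t$ of $h_t$, then $h_t$ is in a stray cluster.
\end{itemize}

Suppose that there is a stray cluster $B$. We first show that some guide is in a stray cluster. If $B$ has no guide, then $c_B$ is within $O(1/\Omega)$ of a convex combination $c$ of contacts. The first coordinate $\rho$ of $c$ is in $[1,\eta_T]$, and $c$ is within $\rho/10$ of the first axis. The smallest $t$ with $\eta_t\ge\rho$ satisfies $\rho\ge\eta_t/2$. Hence $|c-h_t|\le0.6\eta_t$, and $(*)$ applies.

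Now let $t$ be the smallest index such that $h_t$ is in a stray cluster. For large $Z$, the centroid of that cluster is within $1/10$ of $h_t$. If $t>0$, it is within $0.62\eta_{t-1}$ of $h_{t-1}$, and $(*)$ contradicts the choice of $t$. Thus $t=0$, and some centroid has norm at most $2$. By stability, each anchor $a_i$ is within $|a_i|+2$ of its own centroid.

Suppose that a cluster contains two anchors $a_i$ and $a_j$, where $j>i$ is the largest index in the cluster. No anchor of the cluster is heavier than $a_j$, and all anchors have a positive second coordinate. Hence the second coordinate of the centroid is at least
\[
jR^j/k-O(1/\Omega)\ \ge\ 40k^2R^i-1\ \ge\ 20|a_i|-1 .
\]
This centroid is farther than $|a_i|+2$ from $a_i$, which is impossible. So the anchors occupy $k$ different clusters, and none is left for $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By Lemmas~\ref{le:frame} and~\ref{le:stray3}, a stable $k$-partition assigns each edge to one of its ends. By Lemma~\ref{le:contact} we have $(q_e-a_v)/\rho_e=(1,0,0)+O(\eps)$ for all $e$ and $v$. Therefore
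\[
\vec x_v=(x_v,0,0)+O(\eps)\qquad\text{and}\qquad\frac{\pull(e)-t_e}{\rho_e}=\gap(e)+O(\eps).
\]
Since $1/\rho_e\le\eps$, Lemma~\ref{le:frame} shows that the orientation satisfies all inequalities with error $O(\eps)$. For small $\eps$ the error is below $\delta$, and the orientation is a solution. The theorem follows from Theorem~\ref{thm:orientation} and Lemma~\ref{le:member}.
\end{proof}

\section{Algorithm for small weights}
\label{sec:algorithm}

Let $N=w(X)$. For $k=n$ the singletons are strictly stable, so we assume that $k<n$. Then every $k$-partition has positive cost.

We test a partition one pair of cells at a time, which resembles the test in~\cite{BCMP18}. Two clusters are \DEF{compatible} if each point in either of them is strictly closer to its own centroid than to the centroid of the other. A partition is strictly stable exactly when all pairs are compatible. An incompatible pair can be repaired in two ways. If the centroids are far apart, moving one point saves a lot. If they are close, one of them is almost redundant and is more useful elsewhere.

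\begin{lemma}\label{le:repair}
Given a $k$-partition of cost $\Phi$ that is not strictly stable, we can compute with $O(nkd)$ arithmetic operations a $k$-partition of cost at most $\bigl(1-\frac2{nN^2}\bigr)\Phi$.
\end{lemma}
\begin{proof}
We find distinct clusters $A,B$ and a point $p\in A$ with $|p-c_B|\le|p-c_A|$. Let $\Delta$ be the right side of~\eqref{eq:merge}. Note that $\Delta\le N|c_A-c_B|^2/4$.

Suppose first that $\Delta<\Phi/(2n)$. We merge $A$ and $B$, which gives $k-1$ clusters of total cost $\Phi+\Delta$. Some point $p'$, in a cluster $A'$ of this partition, has $w(p')|p'-c_{A'}|^2\ge\Phi/n>0$. In particular $A'\ne\{p'\}$. We make $\{p'\}$ a new cluster, which saves at least $\Phi/n$ by~\eqref{eq:remove}. The net saving is at least $\Phi/(2n)\ge2\Phi/(nN^2)$, because $N\ge2$.

Suppose now that $\Delta\ge\Phi/(2n)$. By the triangle inequality, $r=|p-c_A|$ is at least $|c_A-c_B|/2>0$. In particular $A\ne\{p\}$. We move $p$ from $A$ to $B$. By \eqref{eq:remove} and~\eqref{eq:add}, this saves at least
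\[
r^2w(p)^2\Bigl(\frac1{w(A)-w(p)}+\frac1{w(B)+w(p)}\Bigr)\ \ge\ \frac{4r^2}N\ \ge\ \frac{|c_A-c_B|^2}N\ \ge\ \frac{4\Delta}{N^2}\ \ge\ \frac{2\Phi}{nN^2}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:algorithm}
For $n$ points in $\QQ^d$ with positive integer weights of sum $N$, a strictly stable $k$-partition can be computed with $O(n^2N^2kd\log N)$ arithmetic operations on numbers of polynomial length. If a $k$-partition is supplied with the input, the cost of the output is at most its cost.
\end{theorem}
\begin{proof}
We start with the farthest-point traversal of Gonzalez~\cite{Gonzalez85}. Pick any $p_1\in X$ and, for $i=2,\dots,k+1$, let $p_i$ be a point of $X$ farthest from $\{p_1,\dots,p_{i-1}\}$. Let $r>0$ be the distance from $p_{k+1}$ to $\{p_1,\dots,p_k\}$. Assigning each point to a closest point among $p_1,\dots,p_k$ gives a $k$-partition of cost at most $Nr^2$. On the other hand, $p_1,\dots,p_{k+1}$ have pairwise distances at least $r$, and in any $k$-partition two of them share a cluster. Thus every $k$-partition costs at least $r^2/2$.

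We take this partition, or the supplied one if it is cheaper, and apply Lemma~\ref{le:repair} until the partition is strictly stable. The cost can drop by a factor of at most $2N$ in total, so there are at most $\frac12nN^2\ln(2N)$ steps. Each step computes the centroids and the squared distances directly from the input points, so the numbers keep polynomial length.
\end{proof}

Near the centroids of a strictly stable partition, each point keeps its closest center. These centroids are therefore a strict local minimum, in the usual sense, of the $k$-means objective $(c_1,\dots,c_k)\mapsto\sum_pw(p)\min_i|p-c_i|^2$.

A list of $n$ points with repetitions is a weighted set of total weight $n$. We obtain the following.

\begin{corollary}
For a list of $n$ points in $\QQ^d$, at least $k$ of them distinct, a fixed point of Lloyd's method with $k$ nonempty clusters can be computed in polynomial time, using $O(n^4kd\log n)$ arithmetic operations. In particular, this problem is not PLS-complete unless $\mathrm{PLS}=\mathrm{FP}$.
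\end{corollary}

\section{Conclusions}

Finding a fixed point of Lloyd's method takes polynomial time when the weights are written in unary, and it is PLS-complete when they are written in binary. The following questions remain.
\begin{itemize}
\item Is the problem with binary weights PLS-complete in the plane? Section~\ref{sec:three} uses cells that touch pairwise, which is not possible there.
\item How fast can a fixed point be found for unweighted points? We have not tried to optimize the bound of $O(n^3\log n)$ steps.
\item Lemma~\ref{le:repair} moves one point at a time. Does the number of steps stay polynomial if these moves are replaced by full iterations of Lloyd's method?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{AMR11}
D.~Arthur, B.~Manthey, and H.~R\"oglin.
Smoothed analysis of the $k$-means method.
\emph{J. ACM} 58(5), Article 19, 2011.

\bibitem{AV06}
D.~Arthur and S.~Vassilvitskii.
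How slow is the $k$-means method?
\emph{Proc. 22nd Symposium on Computational Geometry}, pp.~144--153, 2006.

\bibitem{BCMP18}
\'E.~Bonnet, S.~Cabello, B.~Mohar, and H.~P\'erez-Ros\'es.
The inverse Voronoi problem in graphs.
arXiv:1811.12547, 2018.

\bibitem{CMRR18}
V.~Cohen-Addad, A.~de~Mesmay, E.~Rotenberg, and A.~Roytman.
The bane of low-dimensionality clustering.
\emph{Proc. 29th ACM-SIAM Symposium on Discrete Algorithms}, 2018. arXiv:1711.01171.

\bibitem{Gonzalez85}
T.~F. Gonzalez.
Clustering to minimize the maximum intercluster distance.
\emph{Theor. Comput. Sci.} 38:293--306, 1985.

\bibitem{HS05}
S.~Har-Peled and B.~Sadri.
How fast is the $k$-means method?
\emph{Algorithmica} 41(3):185--202, 2005.

\bibitem{IKI94}
M.~Inaba, N.~Katoh, and H.~Imai.
Applications of weighted Voronoi diagrams and randomization to variance-based $k$-clustering.
\emph{Proc. 10th Symposium on Computational Geometry}, pp.~332--339, 1994.

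\bibitem{JPY88}
D.~S. Johnson, C.~H. Papadimitriou, and M.~Yannakakis.
How easy is local search?
\emph{J. Comput. Syst. Sci.} 37(1):79--100, 1988.

\bibitem{Kanungo04}
T.~Kanungo, D.~M. Mount, N.~S. Netanyahu, C.~D. Piatko, R.~Silverman, and A.~Y. Wu.
A local search approximation algorithm for $k$-means clustering.
\emph{Comput. Geom.} 28(2--3):89--112, 2004.

\bibitem{Lloyd82}
S.~P. Lloyd.
Least squares quantization in PCM.
\emph{IEEE Trans. Information Theory} 28(2):129--137, 1982.

\bibitem{MMRS24}
B.~Manthey, N.~Morawietz, J.~van Rhijn, and F.~Sommer.
Complexity of local search for Euclidean clustering problems.
\emph{Proc. 35th International Symposium on Algorithms and Computation}, 2024.

\bibitem{RW16}
T.~Roughgarden and J.~R. Wang.
The complexity of the $k$-means method.
\emph{Proc. 24th European Symposium on Algorithms}, LIPIcs 57, Article 78, 2016.

\bibitem{SY91}
A.~A. Sch\"affer and M.~Yannakakis.
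Simple local search problems that are hard to solve.
\emph{SIAM J. Comput.} 20(1):56--87, 1991.

\bibitem{SV08}
A.~Skopalik and B.~V\"ocking.
Inapproximability of pure Nash equilibria.
\emph{Proc. 40th ACM Symposium on Theory of Computing}, pp.~355--364, 2008.

\bibitem{TV10}
M.~Telgarsky and A.~Vattani.
Hartigan's method: $k$-means clustering without Voronoi.
\emph{Proc. 13th International Conference on Artificial Intelligence and Statistics}, pp.~820--827, 2010.

\bibitem{Vattani11}
A.~Vattani.
$k$-means requires exponentially many iterations even in the plane.
\emph{Discrete Comput. Geom.} 45(4):596--616, 2011.

\end{thebibliography}
\end{document}
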